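\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\def\C{{\mathbb C}}
\def\N{{\mathbb N}}
\def\Z{{\mathbb Z}}
\def\cH{{\mathcal H}}
\def\cT{{\mathcal T}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[Sinh-Gordon equation with collapsing sources]{Blow-up limits for the sinh-Gordon equation with collapsing sources and bubbling of harmonic maps into the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Sinh-Gordon equation, Blow-up analysis, Collapsing singularities, Harmonic maps, Bubble trees.}
\subjclass[2020]{35J61, 35B44, 58E20, 53C43.}

\begin{abstract}
We determine all the blow-up values of the sinh-Gordon equation
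$$\Delta u+|H_1|^2e^u-|H_2|^2e^{-u}=0\qquad\mathrm{in}~B_1\subset\C,$$
where $H_1,H_2$ are holomorphic and any number of their zeros collapse at the blow-up point. The list is explicit and each of its elements is attained. We also obtain a necessary and sufficient condition for holomorphic and antiholomorphic spheres of given total degrees to bubble off, locally, from a given harmonic map into $S^2$.
\end{abstract}

\maketitle

\section{Introduction}

This paper is devoted to the local masses of blow-up sequences for the equation
\begin{equation}\label{eq}
\Delta u+h_1e^u-h_2e^{-u}=0\quad\mathrm{in}~B_1\subset\C,\qquad h_i=|H_i|^2,
\end{equation}
where $H_1,H_2$ are holomorphic. Their zeros act as singular sources, and we allow them to collapse at the blow-up point.
\medskip

The sinh-Gordon equation comes from the statistical theory of vortices of both signs \cite{o,jm} and from constant mean curvature surfaces \cite{w}. The form \eqref{eq} is the one that occurs in geometry. If $\varphi:B_1\to S^2$ is a harmonic map, its holomorphic and antiholomorphic energy densities
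\begin{equation}\label{dens}
w_1=\tfrac12|\nabla\varphi|^2+\mathrm{Jac}\,\varphi,\qquad w_2=\tfrac12|\nabla\varphi|^2-\mathrm{Jac}\,\varphi
\end{equation}
can be written as $w_1=h_1e^u$, $w_2=h_2e^{-u}$ for a solution of \eqref{eq}, and every solution arises in this way. The zeros of $H_1H_2$ are those of the Hopf differential. For the Gauss map of a constant mean curvature surface they are the branch points and the umbilics, which may collide in a degenerating family.
\medskip

For $h_2\equiv0$ we have the Liouville equation. Without sources its local masses are multiples of $8\pi$, and blow-up forces concentration \cite{bm,ls}. Lin and Tarantello \cite{lt} discovered that the second property fails when sources collapse; see also \cite{lly,t}.
\medskip

For the sinh-Gordon equation without sources, Jost, Wang, Ye and Zhou \cite{jwyz} proved that the two local masses are $8\pi$ times two consecutive triangular numbers. Jevnikar, Wei and Yang \cite{jwy} extended this to arbitrary smooth positive $h_1,h_2$, and examples were constructed in \cite{ew,gp}. One fixed source was treated by Cui, Wei, Yang and Zhang \cite{cwyz}; see Nie \cite{n} for Toda systems with constant coefficients. In \cite{jwyz,jwy,cwyz} a Pohozaev identity confines the masses to a parabola. This identity is lost when two distinct sources collide, and to our knowledge the possible masses were not known in that case.
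\medskip

There is a parallel question for harmonic maps. A sequence with bounded energy subconverges to a bubble tree \cite{su,jo,pa}, and one would like to know which bubbles can really be attached to a given limit map. Obstructions, mostly for a single bubble or for maps defined on a sphere, were found in \cite{to,y,r,qy}. For the target $S^2$ we answer the local question completely at the level of energy and degree, for any number of bubbles of either orientation.
\medskip

We now describe the setting. Fix $a=(a_1,a_2)\in\N^2$, where $\N=\{0,1,2,\dots\}$. Let $u_k$ be smooth solutions of
\begin{equation}\label{seq}
\Delta u_k+w_1^k-w_2^k=0\ \ \mathrm{in}~B_1,\qquad w_1^k=|H_1^k|^2e^{u_k},\quad w_2^k=|H_2^k|^2e^{-u_k},
\end{equation}
where, counting multiplicities,
\begin{equation}\label{h1}
H_i^k\ \text{is holomorphic and has exactly $a_i$ zeros, all tending to $0$.}
\end{equation}
We assume that for every compact $K\subset B_1\setminus\{0\}$ and all large $k$
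\begin{equation}\label{h2}
\max_Kw_i^k\le C(K),\qquad \osc_K\log w_i^k\le C(K),\qquad\int_{B_1}w_i^k\le C,\qquad i=1,2.
\end{equation}
After passing to a subsequence we can define the local masses
\begin{equation}\label{sigma}
\sigma_i=\lim_{\delta\to0}\lim_{k\to\infty}\frac1{2\pi}\int_{B_\delta}w_i^k,\qquad i=1,2.
\end{equation}
For $n=(n_1,n_2)\in\Z^2$ set
$$A_1(n)=a_1+1-2(n_1-n_2),\qquad A_2(n)=a_2+1+2(n_1-n_2),$$
and consider the two involutions
$$s_1(n)=\bigl(n_1+A_1(n),\,n_2\bigr),\qquad s_2(n)=\bigl(n_1,\,n_2+A_2(n)\bigr).$$
We call $n$ \emph{dominant} if $A_1(n)>0$ and $A_2(n)>0$. Let
$$
\Sigma^+(a)=\begin{cases}
\{(0,0)\}&\text{if }a_1+a_2\le1,\\
\{n\in\N^2\text{ dominant}\}\setminus\{(1,1)\}&\text{if }a_1+a_2\ge2,\ a_1a_2=0,\\
\{n\in\N^2\text{ dominant}\}&\text{if }a_1a_2\ne0,
\end{cases}
$$
and let $\Sigma(a)$ be the orbit of $\Sigma^+(a)$ under the group generated by $s_1,s_2$.

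\begin{theorem}\label{th1}
If \eqref{seq}--\eqref{h2} hold, then $(\sigma_1,\sigma_2)=4n$ for some $n\in\Sigma(a)$. Conversely, for every $n\in\Sigma(a)$ there is a sequence satisfying \eqref{seq}--\eqref{h2} with $(\sigma_1,\sigma_2)=4n$.
\end{theorem}

Next, let $\varphi$ be a harmonic map from a disk centered at $0$ to the round sphere. Let $b_1,b_2\in\N\cup\{\infty\}$ be the vanishing orders of $\partial\varphi,\bar\partial\varphi$ at $0$, that is, those of $\sqrt{w_1},\sqrt{w_2}$. A pair of real numbers $(n_1,n_2)\neq(0,0)$ \emph{bubbles off} $\varphi$ if, on some $B_r$, there are harmonic maps $\varphi_k$ such that
\begin{equation}\label{bub}
\varphi_k\to\varphi\ \ \text{in }C^\infty_{loc}(B_r\setminus\{0\}),\qquad w_i(\varphi_k)\rightharpoonup w_i(\varphi)+8\pi n_i\delta_0,\quad i=1,2.
\end{equation}
By the energy identity \cite{jo,pa}, $n_1$ and $-n_2$ are then the total degrees of the holomorphic and of the antiholomorphic bubbles.

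\begin{theorem}\label{th2}
A pair $(n_1,n_2)\ne(0,0)$ bubbles off $\varphi$ if and only if it belongs to $\N^2$ and
\begin{enumerate}
\item[(i)] $b_1+b_2\ge2$, that is, the Hopf differential vanishes at $0$ at least to second order;
\item[(ii)] $-b_1\le2(n_1-n_2)\le b_2$;
\item[(iii)] $(n_1,n_2)\ne(1,1)$ in case $b_1=0$ or $b_2=0$.
\end{enumerate}
\end{theorem}

When all the bubbles have the same orientation, the whole tree can be prescribed.

\begin{theorem}\label{th3}
Let $\omega_k:\C\cup\{\infty\}\to S^2$ be holomorphic maps of degree $d\ge1$ which converge to the constant $\varphi(0)$ uniformly outside every neighborhood of $0$. There are harmonic maps $\varphi_k$ satisfying \eqref{bub} with $n=(d,0)$ and
$$\lim_{\delta\to0}\limsup_{k\to\infty}\ \sup_{B_\delta}|\varphi_k-\omega_k|=0$$
if and only if $b_2\ge2d$.
\end{theorem}

\begin{remark}
For $a=(0,0)$, Theorem \ref{th1} gives the pairs $(2m(m+1),2m(m-1))$, $m\in\Z$, of \cite{jwyz,jwy}. In general the Pohozaev identity is replaced by
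$$(\sigma_1-\sigma_2)^2\le4(a_1+1)\sigma_1+4(a_2+1)\sigma_2,$$
with equality exactly on the orbit of the origin; see \eqref{qq}. Two sources already produce infinitely many orbits. For instance, $\Sigma^+(2,0)$ consists of the pairs $(m+1,m)$ with $m\in\N$ and $(m,m)$ with $m\in\N\setminus\{1\}$.
\end{remark}

\begin{remark}
The necessity of (ii) is a local form of the zero count of Eells and Wood \cite{eew}, and that of (i) is a Pohozaev obstruction. The main content of Theorem \ref{th2} is that (iii) is the only further obstruction. Thus any number of spheres can bubble off at a double zero of the Hopf differential. In such a sequence both components of \eqref{seq} blow up, with arbitrarily large masses, while both keep a positive residual density.
\end{remark}

\begin{remark}
We use the holomorphicity of $H_i^k$ throughout, so Theorem \ref{th1} does not contain the result of \cite{jwy} for general smooth coefficients. Theorems \ref{th2} and \ref{th3} are local. For trees with bubbles of both orientations we determine the possible degrees, but not the possible shapes.
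\end{remark}

The proof does not follow the bubbles one by one. Using the loop group method of Dorfmeister, Pedit and Wu \cite{dpw} and the determinants of Segal and Wilson \cite{sw}, we attach to a solution two holomorphic functions whose zeros count the local masses. The poles which appear in this method were studied by Dorfmeister and Haak \cite{dh}. The two functions can be modified by a Wronskian transformation which acts on the masses as $s_1$ or $s_2$. For polynomials this is the recursion of Adler and Moser \cite{am} and the reproduction procedure of Mukhin and Varchenko \cite{mv}; see \cite{gm} for its relation with monodromy free operators. A descent then gives the necessary conditions. For the converse we write three families of models in terms of Hermite polynomials, and show that they survive in any background.
\medskip

Section \ref{s:rep} sets up the holomorphic representation. In Section \ref{s:poh} we identify the local masses with vanishing orders and derive the restrictions on them. Section \ref{s:mod} contains the models, and in Section \ref{s:comb} we combine them and prove the three theorems.

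\

\begin{center}\textbf{Notation}\end{center}

\

We write $B_r$ for the disk of radius $r$ centered at $0$, and $\ord_0f$ for the order of a meromorphic function at $0$. A prime denotes the complex derivative, and $W(y,\tilde y)=y\tilde y'-y'\tilde y$. The standard basis of $\C^2$ is $e_1,e_2$, and $J=\diag(1,-1)$. Constants denoted by $C$ do not depend on $k$, and subsequences are not relabeled.

\section{A holomorphic representation for the sinh-Gordon equation}\label{s:rep}

In this section we encode the solutions of \eqref{eq} by four holomorphic functions.

Let $\Lambda$ be the Banach Lie group of loops $\{|\lambda|=1\}\to SL_2(\C)$ of Sobolev class $H^1$ whose diagonal entries are even and whose off-diagonal entries are odd in $\lambda$. We use three subgroups. The group $\Lambda_u$ consists of the unitary loops, $\Lambda^+$ of the loops which extend holomorphically to $|\lambda|<1$, and $\Lambda^-$ of those which extend to $|\lambda|>1$ with value $I$ at $\infty$. Let $\Pi_+$ be the projection of $L^2(S^1,\C^2)$ onto the Hardy space $\cH^+$ of nonnegative Fourier modes. We need two classical facts, see \cite[Chapter 8]{ps}, \cite{dpw} and \cite{cg}.
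\begin{enumerate}
\item[(F1)] Every $g\in\Lambda$ is uniquely the product of a loop in $\Lambda_u$, called its \emph{unitary part}, and a loop in $\Lambda^+$ which is positive diagonal at $\lambda=0$. The factors depend smoothly on $g$. The group $\Lambda_u\cap\Lambda^+=U(1)$ consists of constant diagonal matrices.
\item[(F2)] A loop $g$ belongs to $\Lambda^-\Lambda^+$ if and only if $\Pi_+g:\cH^+\to\cH^+$ is invertible. On this open set the two factors are unique and depend holomorphically on $g$.
\end{enumerate}

A \emph{frame} is a smooth map $F$ from a disk to $\Lambda_u$ such that
\begin{equation}\label{frame}
F^{-1}dF=\lambda^{-1}\Phi\,dz+\alpha-\lambda\Phi^*d\bar z,\qquad\Phi=\begin{pmatrix}0&p_1\\p_2&0\end{pmatrix},
\end{equation}
where $\Phi$ and the diagonal form $\alpha$ do not depend on $\lambda$. Its \emph{densities} are $w_i=8|p_i|^2$. If $u$ solves \eqref{eq}, the right-hand side of \eqref{frame} is flat for
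$$p_1=\frac{H_1e^{u/2}}{\sqrt8},\qquad p_2=\frac{H_2e^{-u/2}}{\sqrt8},\qquad\alpha=\frac14(u_zdz-u_{\bar z}d\bar z)J.$$
Hence there is a frame with densities $h_1e^u$, $h_2e^{-u}$. Moreover \cite{dpw}, if $S^2$ is identified with the $SU(2)$-conjugacy class of $J$, the harmonic maps of a disk into $S^2$ are exactly the maps $FJF^{-1}|_{\lambda=1}$. With the appropriate orientation of $S^2$, the densities are those in \eqref{dens}.

Left multiplication by a constant element of $\Lambda_u$ does not change \eqref{frame}. We may therefore require that every frame takes at least one value in $\Lambda^-\Lambda^+$, and we do so from now on.

Split $L^2(S^1,\C^2)=\cH_1\oplus\cH_2$, where $\cH_1$ is spanned by the vectors $\lambda^{2j}e_2,\lambda^{2j+1}e_1$, $j\in\Z$, and $\cH_2=\lambda\cH_1$. Both spaces are preserved by $\Lambda$. Set $\cH_i^+=\cH_i\cap\cH^+$ and
$$T_i=\Pi_+F|_{\cH_i^+},\qquad D_i=\det(T_i^*T_i)\in[0,1].$$
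The determinant exists because $F$ is unitary and $[\Pi_+,F]$ is Hilbert--Schmidt. By continuity $T_i$ is Fredholm of index zero, so $F(z)\in\Lambda^-\Lambda^+$ exactly when $D_1(z)D_2(z)>0$.

\begin{proposition}\label{pr:rep}
Let $F$ be a frame on a disk.
\begin{enumerate}
\item There are holomorphic functions $y_i\not\equiv0$ and smooth functions $v_i$ such that $D_i=|y_i|^2e^{-v_i}$ and $\Delta v_i=w_i/2$. Moreover $|\nabla\sqrt{D_i}|\le|p_i|$ wherever $D_i>0$.
\item Away from the zeros of $y_1y_2$ we have $F\in g\Lambda^+$, where $g$ is holomorphic with values in $\Lambda^-$ and
\begin{equation}\label{pot}
g^{-1}g'=\lambda^{-1}\begin{pmatrix}0&f_1\\f_2&0\end{pmatrix},\qquad f_1=K_1\frac{y_2^2}{y_1^2},\quad f_2=K_2\frac{y_1^2}{y_2^2}.
\end{equation}
The $K_i$ are holomorphic in the disk, and the $f_i$ have meromorphic primitives. The function $u=2(v_2-v_1)$ solves \eqref{eq} with $h_i=8|K_i|^2$, and
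\begin{equation}\label{wf}
w_1=8|K_1|^2e^{u}=8|f_1|^2\frac{D_1^2}{D_2^2},\qquad w_2=8|K_2|^2e^{-u}=8|f_2|^2\frac{D_2^2}{D_1^2}.
\end{equation}
\item If $f_1$ and $f_2$ are both holomorphic at a point, then $y_1y_2\ne0$ there.
\item Let $\Gamma\not\equiv0$ be a primitive of $f_1$. For some $R\in\Lambda_u$ and some constant $c\ne0$, the frame $RF$ corresponds to $(K_1,K_2;c\Gamma y_1,y_2)$. In particular $\Gamma y_1$ is holomorphic. The same holds with the indices exchanged.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose a frame is factorized as $F=gF_+$ by (F2), with $F_+|_{\lambda=0}=\diag(\beta,\beta^{-1})$. The form
$$g^{-1}dg=F_+(F^{-1}dF)F_+^{-1}-dF_+F_+^{-1}$$
contains only negative powers of $\lambda$, and none below $\lambda^{-1}$. Hence $g$ is holomorphic and satisfies the differential equation in \eqref{pot} with
\begin{equation}\label{beta}
f_1=\beta^2p_1,\qquad f_2=\beta^{-2}p_2.
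\end{equation}
The entries $G_1,G_2$ of the coefficient of $\lambda^{-1}$ in $g$ are single-valued primitives of $f_1,f_2$.

\smallskip
(1) Fix $z_1$ and apply this observation to $F(z_1)^{-1}F$. For $z$ near $z_1$, the space $F(z_1)^{-1}F(z)\cH_i^+$ is the graph of a Hilbert--Schmidt operator $Z(z):\cH_i^+\to\cH_i\ominus\cH_i^+$ which depends holomorphically on $z$. We have $Z(z_1)=0$, and $Z'(z_1)=(1-\Pi_+)\lambda^{-1}\Phi(z_1)$ has rank at most one and norm $|p_i(z_1)|$.

Let $T=T_i(z_1)$ and $S=\Pi_+F(z_1)(1-\Pi_+)$, and choose an invertible $T_0$ such that $T-T_0$ has finite rank. Since $SZ$ is of trace class,
$$D_i=\det(T_0^*T_0)\,\frac{\bigl|\det\bigl(T_0^{-1}(T+SZ)\bigr)\bigr|^2}{\det(1+Z^*Z)}.$$
Thus locally $D_i=|y|^2e^{-v}$, with $y$ holomorphic, $v$ smooth and $\Delta v(z_1)=4|p_i(z_1)|^2$. By connectedness $y\not\equiv0$, so the zeros of $y$ and the function $\Delta v$ do not depend on the local representation. We take for $y_i$ any holomorphic function on the disk with these zeros.

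If $D_i(z_1)>0$ we may choose $T_0=T$. The singular values of $T$ are at most one, so $\|T^{-1}\|\le D_i^{-1/2}$. At $z_1$ we get
$$|\partial_z\log D_i|=|\mathrm{tr}(T^{-1}SZ')|\le|p_i|D_i^{-1/2},$$
which is the gradient bound.

\smallskip
(2) We have $\cH_2^+=\C e_1\oplus\lambda\cH_1^+$, and the compression of $T_2$ to the second summand is a copy of $T_1$. Let $M=1\oplus T_1$. Since $FF_+^{-1}e_1=ge_1=e_1+O(\lambda^{-1})$, we have $T_2^{-1}e_1=F_+^{-1}e_1$. The Schur complement formula gives
$$\det(M^{-1}T_2)=\langle T_2^{-1}e_1,e_1\rangle^{-1}=\beta,$$
and hence
\begin{equation}\label{DD}
D_2=|\beta|^2D_1.
\end{equation}
Define $K_i$ by \eqref{pot}. Then \eqref{wf} follows from \eqref{beta} and \eqref{DD}. It shows that $K_i$ is locally bounded, so its singularities are removable. Finally $\Delta u=w_2-w_1$ by (1).

\smallskip
(3) In this case the solution $g$ of \eqref{pot} extends holomorphically to the point. Then $g^{-1}F$ is continuous there, and its value lies in the closed subgroup $\Lambda^+$.

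\smallskip
(4) Choose $c\neq0$ and $d$ with $c\Gamma=cG_1+d$ and $|c|^2+|d|^2=1$. Set
\begin{equation}\label{mat}
R=\begin{pmatrix}\bar d&-\bar c\lambda^{-1}\\c\lambda&d\end{pmatrix},\quad
L=\begin{pmatrix}(c\Gamma)^{-1}&0\\c\lambda&c\Gamma\end{pmatrix},\quad
X(t)=\begin{pmatrix}1&t\lambda^{-1}\\0&1\end{pmatrix}.
\end{equation}
Write $g=X(G_1)\gamma$. Conjugation by $\diag(\lambda^{1/2},\lambda^{-1/2})$ makes $R,L,X$ independent of $\lambda$ and turns $\gamma$ into a loop of the form $I+O(\lambda^{-2})$. Therefore $L\gamma L^{-1}\in\Lambda^-$. Also $RX(G_1)=X(\tilde G)L$ with $\tilde G=(\bar dG_1-\bar c)/(c\Gamma)$. So the factorization (F2) of $RF$ is
$$RF=\bigl(X(\tilde G)L\gamma L^{-1}\bigr)(LF_+),$$
and $\beta$ is replaced by $\beta/(c\Gamma)$. Since $R\cH_2^+=\cH_2^+$, the function $D_2$ does not change. By \eqref{DD}, $D_1$ is multiplied by $|c\Gamma|^2$, and by \eqref{beta} the $K_i$ do not change. The statement for $f_2$ follows by exchanging $e_1$ and $e_2$.
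\end{proof}

If $y_i$ has $N_i$ zeros in $B_r$ and none on $\partial B_r$, part (1) yields
\begin{equation}\label{green}
\int_{B_r}w_i=8\pi N_i-2\int_{\partial B_r}\partial_\nu\log D_i.
\end{equation}

\medskip
\noindent{\bf Definition.} Let $(K_1,K_2;y_1,y_2)$ be holomorphic functions, none of them identically zero. A \emph{mutation} replaces $y_1$ by a holomorphic $\tilde y_1$ with $W(y_1,\tilde y_1)=cK_1y_2^2$, or $y_2$ by a holomorphic $\tilde y_2$ with $W(y_2,\tilde y_2)=cK_2y_1^2$, where $c\ne0$ is a constant. The quadruple is \emph{admissible} if near every point finitely many mutations lead to a pair $y_1,y_2$ with $y_1y_2\neq0$ at that point.
\medskip

Admissibility is not affected if $K_1,K_2$ are multiplied by nonzero constants. It is also not affected if $y_1,y_2$ are multiplied by zero-free functions and $K_1,K_2$ are adjusted so that $f_1,f_2$ in \eqref{pot} stay the same.

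\begin{proposition}\label{pr:adm}
The quadruple of a frame is admissible whenever $K_1K_2\not\equiv0$. Conversely, every admissible quadruple on a disk comes from a frame, and the value $g(z_0)\in\Lambda^-$ can be prescribed at any point $z_0$ where $y_1y_2\ne0$.
\end{proposition}

\begin{proof}
If $f_i$ has a pole at a point, so do its primitives. The mutation in Proposition \ref{pr:rep}(4) then lowers the order of $y_i$ there. After finitely many steps both $f_i$ are holomorphic at the point, and Proposition \ref{pr:rep}(3) applies.

For the converse, solve \eqref{pot} along paths starting at $z_0$ and avoiding the zeros of $y_1y_2$. Consider a local mutation $\tilde y_1=c\Gamma y_1$, where $\Gamma'=f_1$. A direct computation shows that $gL^{-1}$, with $L\in\Lambda^+$ as in \eqref{mat}, solves \eqref{pot} for the mutated quadruple. The other direction is symmetric. Hence, in a punctured neighborhood of each zero of $y_1y_2$, there is a single-valued holomorphic map $M$ into $\Lambda^+$ such that $gM$ solves an equation of the form \eqref{pot} with holomorphic coefficients. It follows that $g$ is single-valued and that $gM$ extends across the puncture.

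Let $F$ be the unitary part of $g$, or of $gM$ near a puncture. Then $F^{-1}dF$ has no power of $\lambda$ below $\lambda^{-1}$, and the coefficient of $\lambda^{-1}$ is of type $(1,0)$. By unitarity it has the form \eqref{frame}. These local frames differ by right multiplication by maps into $U(1)$. Circle bundles over a disk are trivial, so they can be glued into a frame with the given $g,f_1,f_2$.

Let $\hat y_1,\hat y_2$ be the functions attached to this frame. Fix a point and carry out on the frame, by Proposition \ref{pr:rep}(4), the mutations which make $y_1y_2$ nonzero there. The quotients $\hat y_i/y_i$ change only by constant factors. At the end they have neither a zero nor a pole at the point, by Proposition \ref{pr:rep}(3). Thus $\hat y_i$ and $y_i$ have the same zeros, and we may take $\hat y_i=y_i$.
\end{proof}

\section{Pohozaev identity and restrictions on the local masses}\label{s:poh}

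We now translate the blow-up problem into a question on limits of holomorphic functions. Let $\cT(a)$ be the set of $n\in\N^2$ for which, on some disk centered at $0$, there are admissible quadruples converging locally uniformly,
\begin{equation}\label{type}
(K_1^k,K_2^k;y_1^k,y_2^k)\to(K_1,K_2;y_1,y_2),\qquad\ord_0K_i=a_i,\quad\ord_0y_i=n_i.
\end{equation}
We always shrink the disk so that the four limits have no zeros other than $0$.

\begin{proposition}\label{pr:type}
The pairs $(\sigma_1,\sigma_2)$ of the sequences satisfying \eqref{seq}--\eqref{h2} are exactly the elements of $4\cT(a)$.
\end{proposition}

We need one lemma for each inclusion.

\begin{lemma}\label{le:mass}
Let $F^k$ be frames on a disk centered at $0$. Suppose that $w_i^k\to w_i$ locally uniformly away from $0$ and $w_i^k\rightharpoonup w_i+8\pi n_i\delta_0$, with $w_i$ integrable. Then $n_i\in\N$. Moreover, there are arbitrarily small $r$ with the following property. After multiplying $F^k$ on the left by a constant loop, we have $D_i^k\ge1/4$ on $\partial B_r$ for large $k$, and on $\overline B_r$ we can take for $y_i^k$ monic polynomials of degree $n_i$ converging to $z^{n_i}$.
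\end{lemma}

\begin{proof}
Let $0<\eta<1/10$. Since $w_1+w_2$ is integrable, there are arbitrarily small $r$ such that
$$\int_{B_r}w_i<\eta,\qquad\int_{\partial B_r}\sqrt{w_i}<\eta,\qquad i=1,2.$$
Normalize $F^k=I$ at the point $z=r$, so that $D_i^k=1$ there. By the gradient bound in Proposition \ref{pr:rep}(1), for large $k$ we have $D_i^k\ge1/4$ and $|\nabla\log D_i^k|\le2(w_i^k)^{1/2}$ in a fixed neighborhood of $\partial B_r$. Then \eqref{green} gives $8\pi|n_i-N_i^k|\le6\eta$. As $\eta$ is arbitrary, $n_i\in\N$, and then $N_i^k=n_i$.

Let $y_i^k$ be the monic polynomial with these $n_i$ zeros. The corresponding $v_i^k$ is uniformly bounded on $\partial B_r$, and $\Delta v_i^k=w_i^k/2$. By Green's representation formula,
$$\limsup_{k\to\infty}v_i^k(z)\le2n_i\log|z|+C,\qquad0<|z|<r.$$
Since $D_i^k\le1$ we have $|y_i^k|^2\le e^{v_i^k}$. So every limit $y$ of $y_i^k$ satisfies $|y|\le C|z|^{n_i}$, and therefore $y=z^{n_i}$.
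\end{proof}

\begin{lemma}\label{le:conv}
Consider admissible quadruples on $B_r$ such that $y_i^k$ has exactly $n_i$ zeros, all tending to $0$. Suppose that $f_i^k\to f_i$ locally uniformly in $B_r\setminus\{0\}$, where $f_i$ is holomorphic in $B_r$. Let $g:B_r\to\Lambda^-$ solve the differential equation in \eqref{pot}, and let $\varphi$ be the harmonic map defined by its unitary part. Then the quadruples come from frames whose harmonic maps satisfy \eqref{bub}, and $D_i^k\to D_i>0$ smoothly away from $0$.
\end{lemma}

\begin{proof}
Fix $z_0\ne0$ and apply Proposition \ref{pr:adm} with $g^k(z_0)=g(z_0)$. Then $g^k\to g$ locally uniformly in $B_r\setminus\{0\}$. By (F1) the unitary parts converge smoothly there, and so do $\varphi_k$, $w_i^k$ and $D_i^k$. The limit $D_i$ is positive in all of $B_r$. Applying \eqref{green} to the sequence and to the limit, we get $\int_{B_\delta}w_i^k\to8\pi n_i+\int_{B_\delta}w_i$ for every $\delta<r$.
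\end{proof}

\noindent{\em Proof of Proposition \ref{pr:type}.}
Assume \eqref{seq}--\eqref{h2}. On compact subsets of $B_1\setminus\{0\}$ the functions $\log w_i^k$ have bounded Laplacian and bounded oscillation, and they are bounded above. So $w_i^k$ converges locally uniformly there along a subsequence, and Lemma \ref{le:mass} applies with $n_i=\sigma_i/4$. By \eqref{wf}, $K_i^k$ has the same zeros as $H_i^k$, and $\log|K_i^k|$ has bounded oscillation on $\partial B_r$. Divide $K_i^k$ by the monic polynomial with these zeros. The logarithm of the modulus of the quotient is harmonic, hence has bounded oscillation in $B_r$. After multiplying $K_i^k$ by constants we obtain \eqref{type} along a subsequence.

Conversely, assume \eqref{type} and replace $K_i^k$ by $K_i^k/k$. On a smaller disk Lemma \ref{le:conv} applies with $f_1=f_2=0$. By Proposition \ref{pr:rep}(2) we obtain solutions of \eqref{seq} with $\sigma_i=4n_i$. After restriction to a still smaller disk and a dilation, \eqref{h1} follows from Hurwitz's theorem and \eqref{h2} from \eqref{wf} and Lemma \ref{le:conv}.
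\hfill$\square$
\medskip

The Pohozaev identity has the following holomorphic form.

\begin{lemma}\label{le:poh}
For an admissible quadruple, the function
$$\Theta=\frac{y_1''}{y_1}+\frac{y_2''}{y_2}-2\frac{y_1'y_2'}{y_1y_2}-\frac{K_1'y_1'}{K_1y_1}-\frac{K_2'y_2'}{K_2y_2}$$
is holomorphic except for at most simple poles at the zeros of $K_1K_2$.
\end{lemma}

\begin{proof}
With $U=K_1y_2^2$, the terms containing $y_1$ add up to $\bigl(y_1''-(U'/U)y_1'\bigr)/y_1$. Differentiating $W(y_1,\tilde y_1)=cU$ shows that this expression is the same for $y_1$ and $\tilde y_1$. Thus $\Theta$ is invariant under mutations. We may then assume $y_1y_2\ne0$ at the point considered, where the claim is evident.
\end{proof}

If $\ord_0K_i=a_i$ and $\ord_0y_i=n_i$, then $\Theta=q(n)z^{-2}+O(z^{-1})$, where
$$q(n)=(n_1-n_2)^2-(a_1+1)n_1-(a_2+1)n_2.$$
Expanding the square, for $\mu\in\Z^2$ we find
\begin{equation}\label{qq}
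q(n-\mu)-q(n)=(\mu_1-\mu_2)^2+A_1(n)\mu_1+A_2(n)\mu_2.
\end{equation}
In particular $q\circ s_i=q$, and $q(n)<0$ for every dominant $n\in\N^2\setminus\{0\}$.

The exceptional pair $(1,1)$ is accounted for by the next lemma.

\begin{lemma}\label{le:exc}
There is no sequence of frames on $B_r$ such that $y_i^k=z-\zeta_i^k$ with $\zeta_i^k\to0$ for $i=1,2$, while $K_1^k$ converges locally uniformly to a function which does not vanish at $0$. The same holds with $K_2^k$ in place of $K_1^k$.
\end{lemma}

\begin{proof}
We omit the index $k$. Since $f_1$ has a meromorphic primitive, its residue
$$(\zeta_1-\zeta_2)\bigl(2K_1(\zeta_1)+(\zeta_1-\zeta_2)K_1'(\zeta_1)\bigr)$$
at $\zeta_1$ vanishes. For large $k$ the second factor is nonzero, so $\zeta_1=\zeta_2$. Then $f_1=K_1$ and $f_2=K_2$ are holomorphic, which contradicts Proposition \ref{pr:rep}(3).
\end{proof}

\begin{proposition}\label{pr:nec}
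The set $\cT(a)$ is invariant under $s_1,s_2$, its dominant elements belong to $\Sigma^+(a)$, and $\cT(a)\subset\Sigma(a)$.
\end{proposition}

\begin{proof}
Assume \eqref{type}. In the punctured disk $f_1^k$ converges to $f_1=K_1y_2^2/y_1^2$, and $\ord_0f_1=A_1(n)-1$. Each $f_1^k$ has a single-valued primitive, so $f_1$ has no residue. Hence $A_1(n)\ne0$, and $f_1$ has a primitive $\Gamma$ with $\ord_0\Gamma=A_1(n)$. Choose primitives $\Gamma^k$ of $f_1^k$ converging to $\Gamma$ in the punctured disk. By Propositions \ref{pr:rep}(4) and \ref{pr:adm}, the quadruples $(K_1^k,K_2^k;\Gamma^ky_1^k,y_2^k)$ are admissible. By the maximum principle they converge in the whole disk, and $\ord_0(\Gamma y_1)=n_1+A_1(n)$. Thus $s_1(n)\in\cT(a)$. In the same way $A_2(n)\ne0$ and $s_2(n)\in\cT(a)$.

If $n$ is not dominant, then $A_i(n)<0$ for some $i$, and $s_i$ decreases $n_1+n_2$. Since $\cT(a)\subset\N^2$, we reach a dominant element after finitely many steps. It remains to show that a dominant $n\in\cT(a)$ lies in $\Sigma^+(a)$.

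Suppose $a_1+a_2\le1$. By Lemma \ref{le:poh}, $(z-z_k)\Theta^k$ is holomorphic in a fixed disk for some $z_k\to0$. It converges away from $0$, so the limit $z\Theta$ is holomorphic too. Therefore $q(n)=0$, and $n=0$ by \eqref{qq}.

Suppose $a_1a_2=0$ and $n=(1,1)$. Absorbing zero-free factors into $K_i^k$, we may assume that $y_i^k$ is monic of degree one. This is excluded by Lemma \ref{le:exc}.
\end{proof}

\section{Polynomial models around two collapsing sources}\label{s:mod}

The goal of this section is to construct admissible quadruples with $a_1+a_2=2$. We start with a criterion that can be checked by finitely many equations. A quadruple is called \emph{simple} if the following two conditions hold.
\begin{enumerate}
\item[(S1)] There is a holomorphic $\tilde y$, having no common zero with $y_2$, such that $W(y_2,\tilde y)=K_2y_1^2$.
\item[(S2)] Every zero $p$ of $y_1$ is simple, $K_1(p)\ne0$, and $K_1y^2/y_1^2$ has no residue at $p$. Here $y$ is a linear combination of $y_2,\tilde y$ with $y(p)\ne0$.
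\end{enumerate}
The residue condition reads
\begin{equation}\label{bethe}
\frac{K_1'}{K_1}+2\frac{y'}{y}=\frac{y_1''}{y_1'}\qquad\text{at }p.
\end{equation}
It does not depend on the choice of $y$, because $W(y_2,\tilde y)$ vanishes at $p$.

A simple quadruple is admissible. Indeed, at a given point we first mutate $y_2$, if necessary, into a function $y$ which does not vanish there. If $y_1$ vanishes at the point, then $K_1y^2/y_1^2$ has a local primitive $\Gamma$ with a simple pole, and $\Gamma y_1$ does not vanish.

\begin{proposition}\label{pr:mod}
In each of the following cases $n$ is dominant, and there is a simple quadruple $(P_1,P_2;y_1,y_2)$ of monic polynomials with $\deg P_i=a_i$ and $\deg y_i=n_i$:
\begin{enumerate}
\item[(I)] $a=(2,0)$ and $n=(m+1,m)$, $m\ge0$;
\item[(II)] $a=(1,1)$ and $n=(m,m)$, $m\ge1$;
\item[(III)] $a=(2,0)$ and $n=(m+1,m+1)$, $m\ge1$.
\end{enumerate}
\end{proposition}

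\begin{proof}
The values of $(A_1,A_2)$ are $(1,3)$, $(2,2)$ and $(3,1)$. The construction is by Darboux transformations. Let $\psi=\psi_m$ be the monic Hermite polynomial of degree $m$. Its zeros are real and simple, and
$$\psi''=z\psi'-m\psi,\qquad\psi_m'=m\psi_{m-1},\qquad\psi_{j+1}=z\psi_j-j\psi_{j-1}.$$

For (I) and (II) we use the following observation. Suppose that $y_1,y_2$ are coprime, that $P_1\ne0$ at the zeros of $y_1$, and that $V=y_1/y_2$ satisfies
\begin{equation}\label{ric}
2V'=P_2V^2-P_1.
\end{equation}
Then the zeros of $y_1$ are simple, and
$$P_2V^2=\Bigl(2V+\int P_1\Bigr)',\qquad\frac{P_1}{V^2}=\Bigl(\frac2V+\int P_2\Bigr)'.$$
So the quadruple is simple, with $\tilde y=2y_1+y_2\int P_1$.

\medskip
\noindent{\bf Case I.} Let $\kappa=2m+1$ and
$$P_1=z^2-2\kappa,\qquad P_2=1,\qquad y_1=z\psi-2\psi',\qquad y_2=\psi.$$
The polynomials $y_1,y_2$ are coprime, and Hermite's equation gives \eqref{ric} for $V=z-2\psi'/\psi$. On the real axis $V'\ge1$ between the poles, so $V$ has $m+1$ real zeros. These are all the zeros of $y_1$, and $P_1=-2V'\ne0$ at each of them.

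\medskip
\noindent{\bf Case II.} Let $s=\sqrt m$ and
$$P_1=z+2s,\qquad P_2=z-2s,\qquad y_1=\psi+\psi'/s,\qquad y_2=\psi-\psi'/s.$$
Again $y_1,y_2$ are coprime. The odd function $\theta=\psi'/(s\psi)$ satisfies $\theta'=z\theta-s(1+\theta^2)$, which is \eqref{ric} for $V=(1+\theta)/(1-\theta)$. At $z=2s$ the quotients $\rho_j=\psi_j/\psi_{j-1}$ satisfy $\rho_1=2s$ and $\rho_{j+1}=2s-j/\rho_j$. By induction $\rho_j>s$ for $j\le m$. Hence $\psi(\pm2s)\ne0$ and $\theta(-2s)=-s/\rho_m\ne-1$, so $y_1(-2s)\ne0$.

\medskip
\noindent{\bf Case III.} Take $\kappa,P_1,P_2,V$ from Case I, and set
$$U_1=\kappa V-z,\qquad U_2=\kappa z-V,\qquad y_i=\frac{\psi U_i}{2m}.$$
Thus $y_1=z\psi-\kappa\psi'/m$ and $y_2=z\psi+\psi'/m$, and both are coprime to $\psi$. From \eqref{ric} we get
$$U_1^2-U_2^2=(\kappa^2-1)(V^2-z^2),\qquad 2U_2'=z^2-V^2,\qquad 2\Bigl(\frac{zV}{U_1}\Bigr)'=P_1\frac{z^2-V^2}{U_1^2}.$$
Therefore
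\begin{equation}\label{prim}
\frac{y_1^2}{y_2^2}=1+2(\kappa^2-1)\Bigl(\frac1{U_2}\Bigr)',\qquad
P_1\frac{y_2^2}{y_1^2}=P_1+2(\kappa^2-1)\Bigl(\frac{zV}{U_1}\Bigr)'.
\end{equation}
The first identity gives (S1) with $\tilde y=zy_2+(\kappa^2-1)\psi/m$.

On the real axis $U_1'\ge\kappa-1>0$, so $y_1$ has $m+1$ real simple zeros. Let $p$ be one of them; then $V(p)=p/\kappa$. If $P_1(p)=0$, then \eqref{ric} gives $V'(p)=1/\kappa<1$, which is impossible. If $y_2(p)\ne0$, the residue condition follows from the second identity in \eqref{prim}. If $y_2(p)=0$, then $U_1(p)=U_2(p)=0$, so $p=0$. In this case $\psi(0)\ne0$, so $m$ is even. Then $P_1$ and $\tilde y$ are even, $y_1$ is odd, and \eqref{bethe} holds by parity.
\end{proof}

We next show that the models survive in an arbitrary background. The finiteness argument in the first step follows the idea of Mukhin and Varchenko \cite{mv} for critical points of master functions.

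\begin{proposition}\label{pr:pers}
Let $a,n,P_1,P_2$ be as in Proposition \ref{pr:mod}. Let $E_1$ be holomorphic in a disk centered at $0$ and let $E_2$ be a polynomial, with $E_1(0)E_2(0)\ne0$. For small $\varepsilon>0$ there are monic polynomials $y_i^\varepsilon$ of degree $n_i$, with zeros of size $O(\varepsilon)$, which form a simple quadruple together with
$$K_i^\varepsilon(z)=E_i(z)\,\varepsilon^{a_i}P_i(z/\varepsilon).$$
\end{proposition}

\begin{proof}
{\bf Step 1.} Let $\mathcal X$ be the set of pairs of monic polynomials of degrees $n_1,n_2$ for which $(P_1,P_2;y_1,y_2)$ is simple. We claim that $\mathcal X$ is finite. In (S1) the function $\tilde y$ is necessarily a polynomial of degree $n_2+A_2(n)$, so $\mathcal X$ is a constructible subset of $\C^{n_1+n_2}$. It is therefore enough to prove that it is bounded.

Otherwise there is a sequence in $\mathcal X$ for which the largest modulus $R_k$ of a zero of $y_1^ky_2^k$ tends to infinity. Replace $z$ by $R_kz$ and make all polynomials monic again. Along a subsequence the quadruples converge to $(z^{a_1},z^{a_2};\hat y_1,\hat y_2)$. All zeros of $\hat y_1\hat y_2$ lie in $\overline B_1$, and at least one lies on $\partial B_1$. Hence $\ord_0\hat y_i=n_i-\mu_i$ with $\mu\in\N^2\setminus\{0\}$.

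By Lemma \ref{le:poh}, for large $k$ the integral $\frac1{2\pi i}\oint z\Theta^kdz$ has the same value on $\partial B_2$ and on a fixed small circle about $0$. The limits of these two values are $q(n)$ and $q(n-\mu)$. Since $n$ is dominant, this contradicts \eqref{qq}.

\medskip
\noindent{\bf Step 2.} We may assume $E_i(0)=1$. We work in the variable $x=z/\varepsilon$, with $K_i=E_i(\varepsilon x)P_i(x)$. Let $N=n_2+A_2(n)+\deg E_2$. The unknowns are the monic polynomials $y_1,y_2$, and a polynomial $\tilde y$ of degree at most $N$ without the term $x^{n_2}$. This makes $n_1+n_2+N$ unknowns.

Both sides of the identity
$$W(y_2,\tilde y)=E_2(\varepsilon x)P_2y_1^2$$
have degree at most $n_2+N-1$, so it amounts to $n_2+N$ equations. Near the model of Proposition \ref{pr:mod}, the zeros of $y_1$ are holomorphic functions of the unknowns, and \eqref{bethe} gives $n_1$ further holomorphic equations. The remaining requirements in (S1) and (S2) are open conditions.

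We thus have a square holomorphic system depending continuously on $\varepsilon$. For $\varepsilon=0$ the model is an isolated solution by Step 1, because $y_1,y_2$ determine the normalized $\tilde y$. An isolated zero of a square holomorphic system has positive local degree. Hence there is a nearby solution for all small $\varepsilon$, and we conclude by returning to the variable $z$.
\end{proof}

\section{Combination of the models and proof of the theorems}\label{s:comb}

In this section we pass from two sources to any number of them. One model accounts for all the mass $n_2$ when $n_1\ge n_2$, and the rest is supplied by simple bubbles.

\begin{proposition}\label{pr:suf}
Let $n\in\Sigma^+(a)$, and let $E_1,E_2$ be holomorphic and zero-free in a neighborhood of $\overline B_r$. Then $(z^{a_1}E_1,z^{a_2}E_2;z^{n_1},z^{n_2})$ is a uniform limit on $B_r$ of admissible quadruples.
\end{proposition}

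\begin{proof}
For $n=0$ the quadruple is itself admissible. Let $n\ne0$. By symmetry we may assume $d=n_1-n_2\ge0$. We select a model $(a^0,n^0)$ from Proposition \ref{pr:mod} and an integer $j\ge0$ as follows.
\begin{itemize}
\item If $d\ge1$, dominance gives $a_1\ge2d$. We take (I) with $m=n_2$, and $j=d-1$.
\item If $d=0$ and $a_1a_2\ne0$, we take (II) with $m=n_1$, and $j=0$.
\item If $d=0$ and $a_1a_2=0$, we may assume $a_1\ge2$, and we have $n_1\ge2$. We take (III) with $m=n_1-1$, and $j=0$.
\end{itemize}
In all cases $n=n^0+(j,0)$ and $a=a^0+(2j+l_1,l_2)$ with $l_1,l_2\in\N$.

Fix a small $t>0$ and a Taylor polynomial $\tilde E_2$ of $E_2$. Let $\Omega=z^j-t^j$ if $j\ge1$, and $\Omega=1$ if $j=0$. Apply Proposition \ref{pr:pers} to the model with the backgrounds
$$(z-t)^{l_1}E_1,\qquad(z-t)^{l_2}\Omega^2\tilde E_2.$$
For small $\varepsilon$ we obtain a simple quadruple $(K_1,K_2;y_1,y_2)$ such that $y_1y_2\ne0$ at the zeros of $\Omega$. By Hermite interpolation there is a polynomial $\chi$, equal to $1$ at these zeros, such that $\chi y_2^2/\Omega^2$ has no residues. For $\delta\ne0$ consider
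\begin{equation}\label{final}
(K_1^*,K_2^*;y_1^*,y_2^*)=\bigl(\Omega^2K_1+\delta\chi y_1^2,\ K_2/\Omega^2;\ \Omega y_1,\ y_2\bigr).
\end{equation}
Condition (S1) is unchanged. Condition (S2) holds both at the zeros of $y_1$ and at those of $\Omega$, because
$$\frac{K_1^*}{(y_1^*)^2}=\frac{K_1}{y_1^2}+\delta\frac{\chi}{\Omega^2}.$$
So \eqref{final} is simple. It is as close as we wish to the required limit if we first choose $\tilde E_2$ close to $E_2$ and $t$ small, then $\varepsilon$ small, and finally $\delta$ small.
\end{proof}

\noindent{\em Proof of Theorem \ref{th1}.}
Proposition \ref{pr:suf} gives $\Sigma^+(a)\subset\cT(a)$. By Proposition \ref{pr:nec}, it follows that $\cT(a)=\Sigma(a)$. Proposition \ref{pr:type} now gives both assertions.
\hfill$\square$
\medskip

\noindent{\em Proof of Theorem \ref{th2}.}
Suppose that $n$ bubbles off $\varphi$. By Lemma \ref{le:mass}, $n\in\N^2$. If $b_1<\infty$, we shrink the disk so that $w_1>0$ away from $0$. By \eqref{wf},
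$$\Delta\log w_1^k=w_2^k-w_1^k+4\pi\sum_p\delta_p,$$
where $p$ runs over the zeros of $K_1^k$ with multiplicity. Integrate this identity over a small disk and compare with the same identity for $\varphi$. We find that for large $k$ the number of these zeros is
$$a_1=b_1+2(n_1-n_2),$$
and they all tend to $0$. Likewise, if $b_2<\infty$ then $K_2^k$ has $a_2=b_2-2(n_1-n_2)$ zeros. These numbers are nonnegative, which proves (ii).

Suppose $n=(1,1)$ and, say, $b_1=0$. Then $a_1=0$. In the normalization of Lemma \ref{le:mass}, $K_1^k$ is zero-free, and by \eqref{wf} its modulus is bounded above and away from zero on $\partial B_r$. A subsequence then contradicts Lemma \ref{le:exc}. This proves (iii).

Suppose $b_1+b_2\le1$. After a dilation \eqref{seq}--\eqref{h2} hold with $a_1+a_2\le1$, and $n$ is dominant because $A_i(n)=b_i+1$. Propositions \ref{pr:type} and \ref{pr:nec} give $n=0$, a contradiction. This proves (i).

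Conversely, let $n\in\N^2$ satisfy (i)--(iii). After a rotation of $S^2$, the map $\varphi$ has a frame with $F(0)=I$. Its functions $g,f_1,f_2$ are holomorphic near $0$, and $\ord_0f_i=b_i$ by \eqref{wf}.

Assume first that $b_1,b_2$ are finite, and write $f_i=z^{b_i}E_i$. Define $a_1,a_2$ by the formulas above. By (ii) we have $a\in\N^2$, and $n$ is dominant. By (i) and (iii), $n\in\Sigma^+(a)$. The quadruples given by Proposition \ref{pr:suf} satisfy $f_i^k\to f_i$ away from $0$, and Lemma \ref{le:conv} yields \eqref{bub}.

If $b_i=\infty$ for one or both indices, then $f_i\equiv0$. For these indices we replace $b_i$ by an integer larger than $2+2|n_1-n_2|$ and take $E_i=1$. We apply Proposition \ref{pr:suf} and then divide $K_i^k$ by $k$. Again $f_i^k\to f_i$, and Lemma \ref{le:conv} concludes the proof.
\hfill$\square$
\medskip

\noindent{\em Proof of Theorem \ref{th3}.}
The condition $b_2\ge2d$ is necessary by Theorem \ref{th2}. Assume that it holds, and normalize $F(0)=I$ as before. The unitary part of the loop $X(t)$ in \eqref{mat} is
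$$R(t)=\frac1{\sqrt{1+|t|^2}}\begin{pmatrix}1&t\lambda^{-1}\\-\bar t\lambda&1\end{pmatrix},$$
and $t\mapsto R(t)JR(t)^{-1}|_{\lambda=1}$ is an oriented stereographic coordinate centered at $\varphi(0)$. In this coordinate $\omega_k$ is a rational function which tends to $0$ away from the origin. Its monic denominator $y_1^k$ therefore tends to $z^d$.

Let $G$ be the primitive of $f_1$ with $G(0)=0$, and set
$$G^k=G+\omega_k,\qquad K_1^k=(G^k)'(y_1^k)^2,\qquad K_2^k=z^{-2d}f_2+\frac1k,\qquad y_2^k=1.$$
These quadruples are admissible for large $k$, since the mutation $G^ky_1^k$ has no common zero with $y_1^k$. Moreover $f_i^k\to f_i$ away from $0$. Lemma \ref{le:conv} gives harmonic maps satisfying \eqref{bub} with $n=(d,0)$.

It remains to identify the bubbles. Write $g^k=\gamma^kX(G^k)$. By \eqref{pot},
$$(\gamma^k)^{-1}(\gamma^k)'=K_2^k(y_1^k)^2\begin{pmatrix}G^k\lambda^{-2}&-(G^k)^2\lambda^{-3}\\\lambda^{-1}&-G^k\lambda^{-2}\end{pmatrix}.$$
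The right-hand side is holomorphic and converges uniformly in a full neighborhood of $0$. Hence $\gamma^k$ converges uniformly near $0$ to $gX(G)^{-1}$, which equals $I$ at $0$. The loops $R(t)$ lie in a compact set. By (F1), the unitary part of $g^k$ is therefore as close as we wish to $R(G^k)$, uniformly on $B_\delta$ minus the poles, when $\delta$ is small and $k$ is large. Finally, the spherical distance between $G^k$ and $\omega_k$ is at most $2|G|\le C\delta$ on $B_\delta$. This completes the proof.
\hfill$\square$

\end{document}
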